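\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}_0}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CT}{\mathcal{T}}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rd}{rdim}

\title{On the Capacity of Acknowledgment-Based Random Access\\ with a Global Clock}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The capacity of a random-access system is the largest packet arrival rate that it can carry with a stable backlog. We determine the capacity of the slotted collision channel with Poisson arrivals when the stations share a clock and each station learns only whether its own transmissions succeed. It equals $1/e$. Rates below $1/e$ were known to be achievable, while the best published upper bound for acknowledgment-based protocols was $0.531$. The converse holds slot by slot: no such protocol has success probability above $1/e$ in any slot, even with common randomness and time-varying arrival rates. The proof combines a monotone coupling with an inequality for increasing events. We derive that inequality by building a sequence of subspaces whose codimensions obey a delayed drift equation. We also determine the capacity under Rayleigh fading with capture, where several packets may be received at once, and attain it with a multi-level scheme. As a side result, we show that delivering a batch of $n$ packets over the collision channel with high probability takes $(e+o(1))n$ slots.
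\end{abstract}

\section{Introduction}

The capacity of a random-access channel measures how much traffic a large population of uncoordinated stations can carry over a shared medium. In the classical model, packets arrive as a Poisson process of rate $\lambda$, each at a new station, and a slot is successful when exactly one packet is sent. If the number of transmissions in a slot is Poisson with mean $G$, the success probability is
\begin{equation}\label{eq:aloha}
Ge^{-G}\le 1/e\approx 0.368 .
\end{equation}
This is the familiar throughput of slotted ALOHA \cite{Abramson,Roberts}. It is not a bound on general protocols, because retransmissions need not be Poisson. If the stations listen to the channel and can distinguish idle slots, successes and collisions, then rate $0.487$ is achievable \cite{MH}. The best published upper bound for that model is $0.568$, due to Tsybakov and Likhanov \cite{TL}. See \cite{Chlebus} for a survey.

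A protocol is \emph{acknowledgment-based} if a station does not listen and learns only the outcomes of its own transmissions. Kelly \cite{Kelly} showed that such protocols are unstable for $\lambda>0.567$. Goldberg, Jerrum, Kannan and Paterson \cite{GJKP} lowered this threshold to $0.531$, and to $0.42$ for the subclass of backoff protocols. Backoff protocols use no common clock, and Goldberg and Lapinskas \cite{GL} recently proved Aldous's conjecture \cite{Aldous} that they are unstable at every positive rate.

With a global clock the picture is different. Goldberg, MacKenzie, Paterson and Srinivasan \cite{GMPS} gave an acknowledgment-based protocol with constant expected delay for every $\lambda<1/e$. The effect of the clock on latency under adversarial arrivals is studied in \cite{CCDKPP}. For Poisson arrivals, these results leave open whether any rate above $1/e$ can be carried without listening. The question is not settled by \eqref{eq:aloha}. A station that has collided knows that it has a competitor, and the clock lets it act on this knowledge in a slot chosen for the purpose. The set of stations that transmit in a later slot can therefore be a complicated function of all the arrivals.

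In this paper we show that this freedom cannot raise the throughput above $1/e$.

\subsection{Summary of the Contributions}

\paragraph{A bound for every slot.}
We prove that an acknowledgment-based protocol succeeds with probability at most $1/e$ in each slot. The protocol may use the global clock, common randomness and knowledge of the arrival rates. No stationarity is assumed. Together with \cite{GMPS}, this shows that the capacity is exactly $1/e$.

The proof uses one structural property of these protocols: adding a packet never cancels a transmission of another packet. A success is then the occurrence of exactly one of many increasing events, each of which is rare. We bound its probability by an inequality for pairwise incomparable sets in a product space, stated as Theorem~\ref{thm:tool}.

For two sets that inequality is due to Seymour \cite{Seymour}, and it follows from the Harris--Kleitman inequality \cite{Harris,Kleitman}. For many small sets, the Harris--Kleitman inequality gives the constant $1/2$ and Gladkov's strengthening \cite{Gladkov} gives $\sqrt2-1$. We need the sharp constant $1/e$. Behague, Kuperus, Morrison and Wright \cite{BKMW} found the extremal construction and conjectured that it maximizes the product of the sizes of the sets. Theorem~\ref{thm:tool} contains that product bound. It serves here as a tool for the converse, and we prove it in full.

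\paragraph{Fading and capture.}
The same argument applies when the receiver decodes every packet whose signal-to-interference-plus-noise ratio is at least $\theta$, under Rayleigh fading with noise power $\sigma^2$. We show that the capacity is $(1+\theta)e^{-\theta\sigma^2}/(e\theta)$. For $\theta<1$ this is a channel with multipacket reception.

\paragraph{A multi-level achievable scheme.}
We give a short proof that every rate below capacity is achievable with bounded mean backlog, for both channels. The scheme follows the tree of nested time intervals introduced in \cite{GMPS}.

\paragraph{Batched arrivals.}
When $n$ packets arrive together, protocols with makespan $O(n)$ are known \cite{BFHKL}. We show that the optimal constant is the reciprocal of the capacity when $n$ is known to the stations.

\subsection{Organization of the paper}
Section~\ref{sec:model} defines the channels and the protocols, and Section~\ref{sec:results} states the results. Section~\ref{sec:tight} discusses the tightness of the bounds. Section~\ref{sec:analysis} proves the converses, and Section~\ref{sec:achievability} presents the achievable schemes. Section~\ref{sec:conclusion} concludes. The proofs of the supporting lemmas are in the appendices.

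\section{Definitions and Problem Formulation}\label{sec:model}

We write $[k]=\{1,\dots,k\}$ and $\NN=\{0,1,2,\dots\}$. Vectors are compared coordinatewise.

\subsection{Channel models}
Time is divided into slots $t=1,2,\dots$. We consider two channels.

On the \emph{collision channel}, a transmission succeeds if and only if it is the only one in its slot.

On the \emph{Rayleigh capture channel}, with parameters $\theta>0$ and $\sigma^2\ge0$, packet $u$ has a gain $h_{u,t}$ in slot $t$. The gains are independent exponential variables of mean one, independent of everything else and unknown to the stations. If $\CT$ is the set of packets sent in slot $t$, then $u\in\CT$ succeeds if and only if
\[
h_{u,t}\ge\theta\Big(\sigma^2+\sum_{v\in\CT\setminus\{u\}}h_{v,t}\Big).
\]

We treat both channels together by setting
\[
(\eta,s)=
\begin{cases}
(1,1)&\text{for the collision channel},\\[2pt]
\big(e^{-\theta\sigma^2},\ \theta/(1+\theta)\big)&\text{for the Rayleigh capture channel},
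\end{cases}
\qquad\quad C:=\frac{\eta}{es}.
\]
Only the following properties are used.
\begin{itemize}
\item[(C1)] For fixed gains, a packet that fails when $\CT$ is sent also fails when any superset of $\CT$ is sent.
\item[(C2)] When $N\ge1$ packets are sent, each succeeds with probability $\eta(1-s)^{N-1}$, where $0^0=1$.
\item[(C3)] Almost surely, at most $1/s$ packets succeed in a slot.
\end{itemize}
They are immediate for the collision channel. For the capture channel, (C1) is clear. Property (C2) is the standard calculation of \cite{AvB}, and follows from $\PP(h\ge x)=e^{-x}$ and $\EE e^{-\theta h}=1/(1+\theta)$. Property (C3) holds because a successful packet carries at least a fraction $s$ of the total received power.

\subsection{Problem formulation}
The numbers of packets arriving at the start of slots $1,2,\dots$ are independent Poisson variables with finite means $\lambda_1,\lambda_2,\dots$. We say that the arrival rate is $\lambda$ if $\lambda_t=\lambda$ for all $t$.

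Each packet has its own station, which leaves as soon as the packet succeeds. The station knows the current time, its arrival slot, a private random seed and a random variable $\omega$ common to all stations. The seeds are i.i.d., and the seeds, $\omega$ and the arrivals are independent. A seed may include a random identifier or the exact arrival instant within a slot.

After each of its transmissions the station learns whether it succeeded, and it learns nothing else. As long as it is present, all these answers have been negative. Its behavior is therefore determined by the set of slots in which it would transmit if it always failed. This gives the following definition.

\begin{definition}
An \emph{acknowledgment-based protocol} is a measurable map that assigns to an arrival slot $\tau$, a seed and a value of $\omega$ a \emph{schedule} $S\subseteq\{\tau,\tau+1,\dots\}$. Each packet is sent in the slots of its schedule until it first succeeds. The map may depend on the channel and on $(\lambda_t)_{t\ge1}$.
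\end{definition}

Let $N_t$ be the number of packets sent in slot $t$, and let $D_t$ be the number delivered in that slot. The \emph{backlog} $B_t$ is the number of packets that have arrived and are still undelivered at the end of slot $t$.

\begin{definition}
A rate $\lambda$ is \emph{achievable} if some acknowledgment-based protocol has $\sup_t\EE B_t<\infty$ at arrival rate $\lambda$. The \emph{capacity} is the supremum of the achievable rates.
\end{definition}

This is a strong notion of stability. The converse below also excludes the usual weaker notions.

\section{Main Results}\label{sec:results}

\subsection{Upper bound on the throughput}

\begin{theorem}\label{thm:slot}
For every acknowledgment-based protocol, all Poisson means $(\lambda_\tau)_{\tau\ge1}$ and every slot $t$,
\[
\EE D_t\le C .
\]
In particular, on the collision channel every slot is successful with probability at most $1/e$.
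\end{theorem}

The proof is given in Section~\ref{sec:analysis}.

\subsection{The capacity}

\begin{theorem}\label{thm:capacity}
The capacity of acknowledgment-based random access equals $C$. That is, it equals
\[
\frac1e\quad\text{for the collision channel},\qquad\qquad
\frac{1+\theta}{e\,\theta}\,e^{-\theta\sigma^2}\quad\text{for the Rayleigh capture channel}.
\]
More precisely, the following hold.
\begin{itemize}
\item[(a)] If $\lambda>C$, every acknowledgment-based protocol has $\EE B_t\ge(\lambda-C)t$ for all $t$, and $B_t/t$ does not tend to zero in probability.
\item[(b)] Every rate $\lambda<C$ is achievable, without common randomness.
\end{itemize}
\end{theorem}

Part (a) is proved in Section~\ref{sec:connection} and part (b) in Section~\ref{sec:multilevel}. For the collision channel, achievability below $1/e$ is due to \cite{GMPS}.

Part (a) implies that the backlog is not tight when $\lambda>C$, so it also rules out positive recurrence in Markovian formulations. It applies in particular to protocols that ignore the clock. Since listening achieves rate $0.487$ on the collision channel \cite{MH}, listening strictly increases the capacity. In \cite{GJKP} this separation was obtained for backoff protocols.

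\subsection{Batched arrivals}
Suppose that exactly $n$ packets arrive in slot $1$ and none arrive later. Let $T^*(n,\delta)$ be the least $t$ for which some acknowledgment-based protocol, which may depend on $n$, delivers all of them by slot $t$ with probability at least $1-\delta$.

\begin{theorem}\label{thm:batch}
If $\delta_n\to0$ and $\delta_n\ge\exp(-n^{1/4})$, then $T^*(n,\delta_n)=(1+o(1))\,n/C$. For the collision channel this is $(e+o(1))n$.
\end{theorem}

The lower bound is proved in Section~\ref{sec:connection}, and the upper bound in Section~\ref{sec:batch}.

\section{On the Tightness of the Bounds}\label{sec:tight}

The bound of Theorem~\ref{thm:slot} can be attained in a single slot.

\begin{example}
Suppose that a Poisson number of packets with mean $G$ arrive in slot $1$ and all are sent at once. By (C2), $\EE D_1=\eta Ge^{-sG}$. This equals $C$ when $G=1/s$.
\end{example}

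The number of increasing events that occur need not resemble a Poisson variable, even when the probability of exactly one is maximal. This is the main difficulty in the converse.

\begin{example}\label{ex:dual}
Let $Y_1,\dots,Y_k$ be independent events, each of probability $1-\gamma/k$, and let $U_i=\bigcap_{j\ne i}Y_j$. The $U_i$ are increasing in the indicators of the $Y_j$, and the number of them that occur is $0$, $1$ or $k$. As $k\to\infty$, the probabilities of none and of exactly one tend to
\[
p_0=1-(1+\gamma)e^{-\gamma},\qquad p_1=\gamma e^{-\gamma}.
\]
At $\gamma=1$ we again have $p_1=1/e$. For small $\gamma$ we have $p_1>p_0\ln(1/p_0)$, whereas a Poisson variable gives equality. Hence monotonicity alone does not bound the success probability by that of a Poisson load with the same idle probability.
\end{example}

Finally, the population must consist of stations that are each unlikely to be active.

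\begin{example}
Two stations with distinct identities that each surely hold a packet can use slots $1$ and $2$ without collision. Corollary~\ref{cor:finite} shows that if each station is active independently with probability at most $\varepsilon$, then identities raise the bound on the collision channel by at most $\varepsilon$.
\end{example}

\section{Analysis and Proof Techniques}\label{sec:analysis}

Call sets $F_1,\dots,F_k\subseteq\NN^m$ \emph{pairwise incomparable} if $x\not\le y$ whenever $x\in F_i$, $y\in F_j$ and $i\ne j$. Such sets are disjoint. Define the compact set
\[
\CA_k=\Big\{(b_1,\dots,b_k):\ b_i=q_i\prod_{j\ne i}(1-q_j)\ \text{ for some }q\in[0,1]^k\Big\}.
\]
It is the set of throughput vectors of $k$ stations that transmit independently, and it is the capacity region of the collision channel without feedback \cite{MM}.

\begin{theorem}\label{thm:tool}
Let $Z=(Z_1,\dots,Z_m)$ have independent $\NN$-valued coordinates, and let $F_1,\dots,F_k\subseteq\NN^m$ be pairwise incomparable. Then $\big(\PP(Z\in F_i)\big)_{i\in[k]}\in\CA_k$.
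\end{theorem}

We first treat the uniform distribution on $\{0,1\}^n$. Let $F_1,\dots,F_k\subseteq\{0,1\}^n$ be pairwise incomparable and put $b_i=2^{-n}|F_i|$. An empty set can be deleted and given $q_i=0$, and the case $k\le1$ is trivial. So we assume that $k\ge2$ and all $b_i>0$. Extend $(b_t)$ to all $t\ge1$ with period $k$, and define
\begin{equation}\label{eq:drift}
\Phi_t=1\quad(t\le0),\qquad\qquad \Phi_t-\Phi_{t-1}=-\,b_t\,\Phi_{t-k}\quad(t\ge1).
\end{equation}
The main step is to show that $\Phi_t$ never becomes negative. We do this by realizing $\Phi_t$ as the relative codimension of a subspace.

Recursions of the form \eqref{eq:drift} appear in Shearer's criterion for the local lemma \cite{Shearer}. The use of relative dimension in place of probability comes from the quantum local lemma \cite{AKS}. Our linear independence argument is a triangularity argument, in the spirit of the algebraic proof of the Marica--Sch\"onheim inequality in \cite{AH}.

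\subsection{A chain of projections}\label{sec:projections}
Fix an integer $L\ge1$. Let $E$ be the tensor product of copies of $\RR^2$ indexed by the pairs $(c,h)$, with \emph{row} $c\in[n]$ and \emph{column} $h\in\{0,1,\dots,2L+3\}$. Give $E$ the standard inner product. The relative dimension of a subspace $W$ is $\rd W=\dim W/\dim E$.

An operator is \emph{supported} on a set of tensor factors if it has the form $A\otimes I$, with $A$ acting on those factors. A subspace is supported on a set of factors if its orthogonal projection is. We use the following elementary facts.
\begin{itemize}
\item Sums, intersections and orthogonal complements of subspaces supported on a set are supported on that set. So are kernels and images of operators supported on it.
\item Operators with disjoint supports commute, and the relative rank of their product is the product of their relative ranks.
\item An operator maps into itself every subspace whose support is disjoint from its own.
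\end{itemize}

Consider the two-dimensional subspace
\[
R=\{T\in\RR^2\otimes\RR^2:\ T_{10}=0,\ T_{00}=T_{11}\}.
\]
Let $r^c_h$ be the orthogonal projection onto $R$ in the factors $(c,h),(c,h+1)$, tensored with the identity on the other factors. Put $\bar r^c_h=I-r^c_h$. For $j\in[L]$ and $x\in\{0,1\}^n$, define the orthogonal projections
\begin{equation}\label{eq:PQ}
P_{j,x}=\prod_{c=1}^n r^c_{2j+x_c},\qquad\qquad Q_{j,x}=\prod_{c=1}^n\bar r^c_{2j+1+x_c}.
\end{equation}
Thus $P_{j,x}$ is supported on columns $2j,2j+1,2j+2$, and $Q_{j,x}$ on columns $2j+1,2j+2,2j+3$. The next lemma is proved in Appendix~\ref{app:proj}.

\begin{lemma}\label{lem:proj}
The projections \eqref{eq:PQ} have the following properties.
\begin{itemize}
\item[(a)] If $x\not\le y$, then $Q_{j,y}P_{j,x}=0$, and, for $j<L$, $Q_{j,x}P_{j+1,y}=0$.
\item[(b)] $Q_{j,x}$ maps $\im P_{j,x}$ bijectively onto $\im Q_{j,x}$, and $\rd\im Q_{j,x}=2^{-n}$.
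\item[(c)] The bijection in (b) also holds when both products in \eqref{eq:PQ} are restricted to the same subset of rows.
\end{itemize}
\end{lemma}

\subsection{Analysis of the codimension drift}\label{sec:drift}
List the points of $F_1,\dots,F_k$ as $x^1,\dots,x^M$. We list $F_1$ first, then $F_2$, and so on, and within each set we order the points by nonincreasing number of ones. Let $f(a)$ be the index of the set that contains $x^a$. Then
\begin{equation}\label{eq:order}
x^{a'}\not\le x^{a}\qquad\text{whenever } a'<a\ \text{ or }\ f(a')\ne f(a).
\end{equation}

A \emph{label} is a pair $\alpha=(j,a)\in[L]\times[M]$. Its \emph{round} is $j$ and its \emph{time} is $t(\alpha)=(j-1)k+f(a)$. We write $P_\alpha=P_{j,x^a}$ and $Q_\alpha=Q_{j,x^a}$. A label $\beta=(j',a')$ is \emph{remote} for $\alpha$ if $t(\beta)\le t(\alpha)-k$. Equivalently,
\begin{equation}\label{eq:remote}
j'\le j-2,\qquad\text{or}\qquad j'=j-1\ \text{ and }\ f(a')\le f(a).
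\end{equation}
We also use a total order $\prec$ on the labels, which is not the order of time. It is the lexicographic order on the triples $(f(a),j,a)$.

We define subspaces $W_\alpha$ and operators $G_\alpha$ round by round. For $\alpha$ in round $j$, let
\[
J_\alpha=\sum_{\beta\text{ remote for }\alpha}W_\beta,\qquad\quad
G_\alpha=Q_\alpha\Pi_\alpha,\qquad\quad
K_j=\bigcap_{\beta\text{ in rounds }\le j-2}\ker G_\beta ,
\]
where $\Pi_\alpha$ is the orthogonal projection onto $J_\alpha^\perp$. An empty sum is $\{0\}$ and an empty intersection is $E$. Finally, let
\begin{equation}\label{eq:W}
W_\alpha=\text{the orthogonal complement of }\ K_j\cap\im P_\alpha\cap\ker G_\alpha\ \text{ in }\ K_j\cap\im P_\alpha .
\end{equation}
Each of these definitions refers to the $W_\beta$ and $G_\beta$ of earlier rounds only. The following lemma is proved in Appendix~\ref{app:triangular}.

\begin{lemma}\label{lem:triangular}
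For every label $\alpha=(j,a)$:
\begin{itemize}
\item[(a)] $J_\alpha$ is supported on columns at most $2j$, $W_\alpha$ on columns at most $2j+2$, and $G_\alpha$ on columns at most $2j+3$;
\item[(b)] $G_\alpha W_\beta=\{0\}$ for every $\beta\prec\alpha$;
\item[(c)] $G_\alpha$ maps $W_\alpha$ bijectively onto $\im G_\alpha$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{lem:positive}
The solution of \eqref{eq:drift} satisfies $\Phi_t\ge0$ for all $t$.
\end{lemma}

\begin{proof}
The sum of the $W_\alpha$ is direct. To see this, suppose that $\sum_\beta w_\beta=0$ with $w_\beta\in W_\beta$ not all zero. Let $\alpha$ be the $\prec$-largest label with $w_\alpha\ne0$. By Lemma~\ref{lem:triangular}(b), $G_\alpha w_\alpha=0$, which contradicts Lemma~\ref{lem:triangular}(c).

For $t\le kL$, let $\Psi_t$ be the relative codimension of $\sum_{t(\beta)\le t}W_\beta$. Then $\Psi_t\ge0$, and $\Psi_t=1$ for $t\le0$. By the definition of $J_\alpha$, the projection $\Pi_\alpha$ has relative rank $\Psi_{t(\alpha)-k}$. Its support is disjoint from that of $Q_\alpha$, by Lemma~\ref{lem:triangular}(a). Hence Lemma~\ref{lem:triangular}(c) and Lemma~\ref{lem:proj}(b) give
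\[
\rd W_\alpha=\rd\im G_\alpha=2^{-n}\,\Psi_{t(\alpha)-k}.
\]
For $1\le t\le kL$ there are exactly $2^nb_t$ labels of time $t$. Since the sum is direct, $\Psi_{t-1}-\Psi_t=b_t\Psi_{t-k}$. Thus $\Phi_t=\Psi_t\ge0$ for $t\le kL$, and $L$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tool}]
We continue with the uniform distribution on $\{0,1\}^n$. In fact $\Phi_t>0$ for all $t$. Otherwise, let $t$ be the first index with $\Phi_t=0$. Since $k\ge2$, we would have $\Phi_{t+1}=-b_{t+1}\Phi_{t+1-k}<0$.

Put $y_t=1-\Phi_t/\Phi_{t-1}$. Then $y_t\in[0,1)$, and $y_t=0$ for $t\le0$. Dividing \eqref{eq:drift} by $\Phi_{t-k}$ gives
\begin{equation}\label{eq:hazard}
b_t=y_t\prod_{u=t-k+1}^{t-1}(1-y_u),\qquad t\ge1 .
\end{equation}
We claim that $y_{t+k}\ge y_t$ for all $t$. This is clear for $t\le0$. For $t\ge1$ it follows by induction from \eqref{eq:hazard} and $b_{t+k}=b_t$. Hence $q_i=\lim_{j\to\infty}y_{i+jk}$ exists for each $i\in[k]$. Passing to the limit in \eqref{eq:hazard} gives $b_i=q_i\prod_{l\ne i}(1-q_l)$, as required.

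For general $Z$, write $Z_l=g_l(\xi_l)$, where the $\xi_l$ are independent and uniform on $[0,1)$, and $g_l(u)=\min\{z:\PP(Z_l\le z)>u\}$. Let $Z^{(d)}$ be obtained by truncating each $\xi_l$ to its first $d$ binary digits before applying $g_l$. Then $Z^{(d)}$ is a nondecreasing function of $md$ fair bits. The preimages of $F_1,\dots,F_k$ under this function are pairwise incomparable, so $(\PP(Z^{(d)}\in F_i))_{i\in[k]}\in\CA_k$. Almost surely each $\xi_l$ is a continuity point of $g_l$, and then $Z^{(d)}=Z$ for all large $d$. Since $\CA_k$ is closed, the theorem follows.
\end{proof}

A set $U\subseteq\NN^m$ is \emph{increasing} if $z\in U$ and $z\le z'$ imply $z'\in U$.

\begin{corollary}\label{cor:one}
Let $Z$ be as in Theorem~\ref{thm:tool}, and let $U_1,\dots,U_k\subseteq\NN^m$ be increasing. Then
\[
\PP\big(Z\text{ lies in exactly one of the }U_i\big)\le\frac1e+\max_i\PP(Z\in U_i).
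\]
\end{corollary}

\begin{proof}
The sets $F_i=U_i\setminus\bigcup_{j\ne i}U_j$ are pairwise incomparable. Indeed, if $z\in F_i$ and $z\le z'$, then $z'\in U_i$, so $z'\notin F_j$ for $j\ne i$. By Theorem~\ref{thm:tool}, $b_i:=\PP(Z\in F_i)=q_i\prod_{j\ne i}(1-q_j)$ for some $q\in[0,1]^k$.

Renumber the sets so that $q_1$ is the largest coordinate, and put $G=\sum_{j\ge2}q_j$. For $i\ge2$ we have $1-q_1\le1-q_i$, and therefore
\[
b_i\le q_i\prod_{j\ge2}(1-q_j)\le q_ie^{-G}.
\]
Thus $\sum_ib_i\le b_1+Ge^{-G}\le\PP(Z\in U_1)+1/e$.
\end{proof}

\subsection{Connection to the throughput}\label{sec:connection}
Fix a collection of potential packets, together with their arrival slots, schedules and gains. For a finite subset $\CP$ of this collection, run the system with only the packets of $\CP$ present. Let $\CT_t(\CP)$ be the set of packets sent in slot $t$ of this run.

\begin{lemma}\label{lem:monotone}
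Let $\CP\subseteq\CP'$. For every $t$, we have $\CT_t(\CP)\subseteq\CT_t(\CP')$, and a packet of $\CP$ that is undelivered after slot $t$ in the run of $\CP$ is also undelivered after slot $t$ in the run of $\CP'$.
\end{lemma}

\begin{proof}
We use induction on $t$. The second claim is trivial for $t=0$. A packet is sent in slot $t$ exactly when $t$ is in its schedule and it is undelivered after slot $t-1$. So the second claim for $t-1$ gives the first claim for $t$.

Now consider a packet that is undelivered after slot $t$ in the run of $\CP$. It is undelivered after slot $t-1$ in both runs. If $t$ is not in its schedule, it remains undelivered in both. Otherwise it fails within $\CT_t(\CP)$, and by (C1) it also fails within $\CT_t(\CP')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slot}]
Fix $t$ and put $\Lambda=\lambda_1+\dots+\lambda_t$. We may assume that $\Lambda>0$. Give each packet an independent \emph{tag} with probability $s$. The tags do not affect the protocol or the channel. Let $N_t'$ be the number of tagged packets sent in slot $t$.

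Given $N_t$, the variable $N'_t$ is binomial with parameters $N_t$ and $s$. Also, the gains in slot $t$ are independent of the set of packets sent in that slot. By (C2),
\begin{equation}\label{eq:tag}
\EE D_t=\eta\,\EE\big[N_t(1-s)^{N_t-1};\,N_t\ge1\big]=\frac\eta s\,\PP(N_t'=1).
\end{equation}
It remains to show that $\PP(N_t'=1)\le1/e$.

Fix $k\ge1$. By the superposition property of the Poisson distribution, the packets that arrive by slot $t$ can be generated as follows. Take $k$ infinite lists of i.i.d.\ potential packets. Each potential packet has an arrival slot, equal to $\tau\le t$ with probability $\lambda_\tau/\Lambda$, and also a seed, gains and a tag. Independently, take i.i.d.\ Poisson variables $Z_1,\dots,Z_k$ of mean $\Lambda/k$. The packets present are the first $Z_i$ entries of list $i$, for each $i\in[k]$.

Condition on $\omega$ and on all the lists. The schedules, gains and tags are now fixed, and the law of $Z=(Z_1,\dots,Z_k)$ is unchanged. Let $U_i\subseteq\NN^k$ be the set of values of $Z$ for which some tagged packet of list $i$ is sent in slot $t$. By Lemma~\ref{lem:monotone}, $U_i$ is increasing. It is contained in $\{z:z_i\ge1\}$, so $\PP(Z\in U_i)\le\Lambda/k$.

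If $N'_t=1$, then $Z$ lies in exactly one of the $U_i$. By Corollary~\ref{cor:one}, the conditional probability of this event is at most $1/e+\Lambda/k$. Averaging over $\omega$ and the lists gives
\[
\PP(N'_t=1)\le\frac1e+\frac\Lambda k .
\]
The left-hand side does not depend on $k$. Letting $k\to\infty$ and using \eqref{eq:tag} completes the proof.
\end{proof}

The same argument covers finite populations with identities.

\begin{corollary}\label{cor:finite}
Consider finitely many stations, each of which independently receives one packet with probability at most $\varepsilon$ and otherwise receives none. The stations may have different arrival slots and may follow different acknowledgment-based protocols. Then $\EE D_t\le C+\eta\varepsilon/s$ for every $t$.
\end{corollary}

\begin{proof}
Repeat the preceding proof with one list of length one for each station, and with $Z_i$ the indicator that station $i$ receives a packet. Now $\PP(Z\in U_i)\le\varepsilon$.
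\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:capacity}(a)]
By Theorem~\ref{thm:slot}, $\EE B_t=\lambda t-\sum_{\tau\le t}\EE D_\tau\ge(\lambda-C)t$. The backlog $B_t$ is at most the total number of arrivals by slot $t$, so the variables $B_t/t$ are bounded in $L^2$. If they tended to zero in probability, their means would also tend to zero. This is impossible when $\lambda>C$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:batch}]
Suppose that a protocol delivers a batch of $n$ packets by slot $t$ with probability at least $1-\delta$. Take an infinite i.i.d.\ list of packets arriving in slot $1$, and an independent Poisson variable $Z$ of mean $\mu=n-n^{2/3}$. Run the same protocol once on the first $n$ packets and once on the first $Z$ packets.

If $Z\le n$ and the first run is complete by slot $t$, then so is the second, by Lemma~\ref{lem:monotone}. The first run is independent of $Z$. Theorem~\ref{thm:slot}, applied to the second run, therefore gives
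\[
Ct\ \ge\ (1-\delta)\,\EE[Z;\,Z\le n]\ =\ (1-\delta)\,\mu\,\PP(Z\le n-1).
\]
By Chebyshev's inequality, $\PP(Z\ge n)\le n^{-1/3}$. Hence $t\ge(1-\delta)(1-o(1))\,n/C$.
\end{proof}

\section{Achievability Schemes}\label{sec:achievability}

\subsection{Single-batch scheme}\label{sec:batch}
A batch is served in successive stages of geometrically decreasing length, and each remaining packet is sent once per stage. Shrinking windows of this kind are standard; see, for example, \cite{GMPS,BFHKL}. The details are in Appendix~\ref{app:batch}.

\begin{lemma}\label{lem:batch}
For every $\varepsilon>0$ there are $c>0$ and $n_*$ with the following property. For each $n\ge n_*$ there is an acknowledgment-based rule that uses at most $(1+\varepsilon)n/C$ slots and delivers every batch of at most $n$ packets completely with probability at least $1-\exp(-cn^{1/3})$.
\end{lemma}

Since $\varepsilon$ is arbitrary, this proves the upper bound in Theorem~\ref{thm:batch}.

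\subsection{Multi-level scheme}\label{sec:multilevel}
We now prove Theorem~\ref{thm:capacity}(b). As in \cite{GMPS}, packets that are not delivered at one time scale are passed to a longer one.

Let $0<\lambda<C$. Choose $\varepsilon>0$ and an integer $m\ge2$ with
\[
(1+\varepsilon)^2\lambda<(1-1/m)\,C .
\]
Let $\ell$ be a large multiple of $2m$, and put $L_i=\ell^{2^i}$ for $i\ge0$. Thus $L_i=L_{i-1}^2$.

\paragraph{Slots and frames.}
The slots not divisible by $m$ have \emph{level} $0$. For $i\ge1$, the slots congruent to $m2^{i-1}$ modulo $m2^i$ have level $i$. An \emph{$i$-frame} is an interval $F=(uL_i,(u+1)L_i]$ with $u\in\NN$. For $i\ge1$ it consists of $L_{i-1}$ frames of level $i-1$, called its \emph{children}.

The \emph{window} of an $i$-frame $F$ is the set of level-$i$ slots in $F+2L_i$. It has $(1-1/m)L_0$ slots if $i=0$, and $L_i/(m2^i)$ slots if $i\ge1$. The windows of distinct frames are disjoint. Since $2L_{i-1}\le L_i$, the windows of the children of $F$ end before the window of $F$ begins.

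\paragraph{Transmission.}
Put $n_0=\lceil(1+\varepsilon)\lambda L_0\rceil$, and $n_i=\lceil4\lambda L_{i-1}\rceil$ for $i\ge1$. For $i=0,1,2,\dots$, a packet that is still undelivered runs the rule of Lemma~\ref{lem:batch}, with parameter $n_i$, in the window of the $i$-frame in which it arrived.

If $\ell$ is large enough, then for all $i$ we have $n_i\ge n_*$, and the window has at least $(1+\varepsilon)n_i/C$ slots. For $i=0$ this follows from the choice of $\varepsilon$ and $m$. For $i\ge1$ it follows from $L_{i-1}\ge2^{i-1}\ell$. So this is an acknowledgment-based protocol.

\paragraph{Failure probabilities.}
Call a frame \emph{bad} if some packet that arrived in it is undelivered at the end of its window. Up to that time, the packets of the frame share slots only with each other. Hence distinct $i$-frames are bad independently, with a common probability $\pi_i$. We claim that, for large enough $\ell$,
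\begin{equation}\label{eq:pi}
\pi_i\le L_i^{-6}\qquad\text{for all }i\ge0 .
\end{equation}

A $0$-frame has more than $n_0$ arrivals with probability exponentially small in $\ell$. Together with Lemma~\ref{lem:batch}, this gives \eqref{eq:pi} for $i=0$.

Let $i\ge1$ and write $L=L_{i-1}$. Suppose that no child has more than $2\lambda L$ arrivals and that at most two children are bad. Then at most $n_i$ packets enter the window. A Poisson variable of mean $\mu$ exceeds $2\mu$ with probability at most $e^{-\mu/3}$. Therefore
\[
\pi_i\le Le^{-\lambda L/3}+(L\pi_{i-1})^3+\exp\big(-c(4\lambda L)^{1/3}\big).
\]
By induction the middle term is at most $L^{-15}$. If $\ell$ is large, the whole right-hand side is at most $L^{-12}=L_i^{-6}$ for every $L\ge\ell$. This proves \eqref{eq:pi}.

\paragraph{Backlog.}
Let $Y(F)$ be the number of packets of an $i$-frame $F$ that are undelivered at the end of its window. It is at most the number of arrivals in $F$, and it is zero unless $F$ is bad. By the Cauchy--Schwarz inequality and \eqref{eq:pi},
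\[
\EE Y(F)\le(\lambda L_i+1)\,L_i^{-3}.
\]

At the end of slot $t$, a packet that arrived in slot $\tau$ has age $t-\tau+1$. The expected number of packets of age less than $3L_0$ is at most $3\lambda L_0$. An undelivered packet with age in $[3L_i,3L_{i+1})$ has passed its level-$i$ window. It is therefore counted in $Y(F)$ for one of at most $3L_i+1$ frames $F$ of level $i$. Hence, for every $t$,
\[
\EE B_t\le3\lambda L_0+\sum_{i\ge0}(3L_i+1)(\lambda L_i+1)L_i^{-3}<\infty .
\]
The right-hand side does not depend on $t$. This completes the proof of Theorem~\ref{thm:capacity}. \qed

\section{Conclusion}\label{sec:conclusion}
We determined the capacity of acknowledgment-based random access with a global clock. It is $1/e$ on the collision channel and $(1+\theta)e^{-\theta\sigma^2}/(e\theta)$ under Rayleigh fading with capture. In both cases it equals the best throughput of a single slot with Poisson load, and no protocol exceeds this value in any slot. The converse depends on monotonicity, so it does not apply to stations that listen to the channel. For protocols without a clock it gives an upper bound only, and we do not address Kelly's question \cite{Kelly} of whether any positive rate is achievable in that model.

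\appendix

\section{Proof of Lemma~\ref{lem:proj}}\label{app:proj}
Operators in different rows commute, so products of the form $QP$ can be computed row by row.

(a) Choose a row $c$ with $x_c=1$ and $y_c=0$. The factor of $Q_{j,y}P_{j,x}$ in this row is $\bar r^c_{2j+1}r^c_{2j+1}=0$. The factor of $Q_{j,x}P_{j+1,y}$ in this row is $\bar r^c_{2j+2}r^c_{2j+2}=0$.

(b), (c) We first check that
\begin{equation}\label{eq:transversal}
(R\otimes\RR^2)\cap(\RR^2\otimes R)=\{0\}\qquad\text{in }\RR^2\otimes\RR^2\otimes\RR^2 .
\end{equation}
A tensor $T$ in the intersection satisfies, for $i\in\{0,1\}$,
\[
T_{10i}=0,\qquad T_{00i}=T_{11i},\qquad T_{i10}=0,\qquad T_{i00}=T_{i11}.
\]
Thus $T_{100}=T_{101}=T_{010}=T_{110}=0$. It follows that $T_{011}=T_{000}=T_{110}=0$ and $T_{001}=T_{111}=T_{100}=0$. This proves \eqref{eq:transversal}.

The kernel of $\bar r^c_{h+1}$ is $\im r^c_{h+1}$. By \eqref{eq:transversal}, $\bar r^c_{h+1}$ is injective on $\im r^c_h$. Both $\im r^c_h$ and $\im\bar r^c_{h+1}$ have relative dimension $1/2$, so $\bar r^c_{h+1}$ maps the first bijectively onto the second. Apply this with $h=2j+x_c$ in each row under consideration. A tensor product of bijections is a bijection, which gives (b) and (c). \qed

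\section{Proof of Lemma~\ref{lem:triangular}}\label{app:triangular}

\paragraph{Part (a).}
We use induction on the round $j$. The subspace $J_\alpha$ is a sum of subspaces $W_\beta$ from rounds at most $j-1$, so it is supported on columns at most $2j$. Hence $\Pi_\alpha$ commutes with $Q_\alpha$, and
\[
G_\alpha=Q_\alpha\Pi_\alpha=\Pi_\alpha Q_\alpha
\]
is supported on columns at most $2j+3$. By induction, $K_j$ is supported on columns at most $2(j-2)+3=2j-1$. Also, $\im P_\alpha$ is supported on columns at most $2j+2$. In view of \eqref{eq:W}, it remains to show that $\im P_\alpha\cap\ker G_\alpha$ is supported on columns at most $2j+2$.

Write $x=x^a$ and $Q_\alpha=Q'Q''$, where
\[
Q'=\prod_{c:\,x_c=1}\bar r^c_{2j+2},\qquad
Q''=\prod_{c:\,x_c=0}\bar r^c_{2j+1},\qquad\text{and let}\quad
P'=\prod_{c:\,x_c=1}r^c_{2j+1}.
\]
Then $\im P_\alpha\subseteq\im P'$. The operator $Q''$ acts on rows different from those of $P'$, and $\Pi_\alpha$ acts on columns different from those of $P'$. Hence $Q''\Pi_\alpha$ maps $\im P'$ into itself. By Lemma~\ref{lem:proj}(c), $Q'$ is injective on $\im P'$.

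For $w\in\im P_\alpha$, it follows that $G_\alpha w=Q'(Q''\Pi_\alpha w)$ vanishes if and only if $Q''\Pi_\alpha w$ vanishes. So
\[
\im P_\alpha\cap\ker G_\alpha=\im P_\alpha\cap\ker(Q''\Pi_\alpha).
\]
Both subspaces on the right are supported on columns at most $2j+2$.

\paragraph{Part (b).}
Let $\beta=(j',a')\prec\alpha=(j,a)$. Then $f(a')\le f(a)$. Recall that $W_\beta\subseteq K_{j'}\cap\im P_\beta$. There are four cases.
\begin{itemize}
\item $j'\le j-1$. By \eqref{eq:remote}, $\beta$ is remote for $\alpha$. Hence $W_\beta\subseteq J_\alpha=\ker\Pi_\alpha$.
\item $j'=j$. Then $a'<a$, so $x^{a'}\not\le x^a$ by \eqref{eq:order}. The first identity of Lemma~\ref{lem:proj}(a) gives $Q_\alpha P_\beta=0$.
\item $j'=j+1$. Since $\beta\prec\alpha$, we must have $f(a')<f(a)$. So $x^a\not\le x^{a'}$ by \eqref{eq:order}. The second identity of Lemma~\ref{lem:proj}(a) gives $Q_\alpha P_\beta=0$.
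\item $j'\ge j+2$. Then $W_\beta\subseteq K_{j'}\subseteq\ker G_\alpha$, by the definition of $K_{j'}$.
\end{itemize}
Since $G_\alpha=Q_\alpha\Pi_\alpha=\Pi_\alpha Q_\alpha$, in each case $G_\alpha W_\beta=\{0\}$.

\paragraph{Part (c).}
By \eqref{eq:W}, $G_\alpha$ is injective on $W_\alpha$, and
\begin{equation}\label{eq:image}
G_\alpha W_\alpha=G_\alpha(K_j\cap\im P_\alpha).
\end{equation}
We prove surjectivity by induction on $j$. Let $\mathcal B$ be the set of labels in rounds at most $j-2$, and let $J=\sum_{\beta\in\mathcal B}W_\beta$. Consider the linear map
\[
\bigoplus_{\beta\in\mathcal B}W_\beta\longrightarrow\bigoplus_{\gamma\in\mathcal B}\im G_\gamma,\qquad
(w_\beta)_\beta\longmapsto\Big(G_\gamma\sum_\beta w_\beta\Big)_\gamma ,
\]
between external direct sums. By part (b), it is block triangular for the order $\prec$. By the induction hypothesis, its diagonal blocks are bijections. So it is surjective.

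Thus for every $v\in E$ there is $w\in J$ with $G_\gamma w=G_\gamma v$ for all $\gamma\in\mathcal B$, and then $v-w\in K_j$. This shows that
\[
E=J+K_j ,
\]
which is also true, trivially, when $\mathcal B$ is empty.

By part (a), $J$ and $K_j$ are supported on columns at most $2j-1$. The projection $P_\alpha$ is supported on columns at least $2j$, so it maps each of them into itself. Applying $P_\alpha$ to the last display gives
\[
\im P_\alpha=(J\cap\im P_\alpha)+(K_j\cap\im P_\alpha).
\]
Every label in $\mathcal B$ is remote for $\alpha$, so $G_\alpha J=\{0\}$. Using \eqref{eq:image} and Lemma~\ref{lem:proj}(b), we conclude that
\[
G_\alpha W_\alpha=G_\alpha(\im P_\alpha)=\Pi_\alpha Q_\alpha(\im P_\alpha)=\Pi_\alpha(\im Q_\alpha)=\im G_\alpha .
\]
This completes the proof. \qed

\section{Proof of Lemma~\ref{lem:batch}}\label{app:batch}
We use McDiarmid's inequality \cite{McDiarmid}. If a function $X$ of $m$ independent variables changes by at most $\Delta$ when one variable is changed, then for $u\ge0$,
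\[
\PP(X\ge\EE X+u)\le\exp\big(-2u^2/(m\Delta^2)\big).
\]

Put $p=\eta/e$, so that $C=p/s$. For a real $\nu>1$, a \emph{stage of size $\nu$} consists of $w=\lceil s\nu\rceil$ slots. Each remaining packet is sent in one of them, chosen uniformly and independently.

Suppose that $m$ packets enter the stage, with $1\le m\le\nu$. By (C2), each succeeds with probability
\begin{equation}\label{eq:stage}
\eta\,(1-s/w)^{m-1}\ge\eta\,(1-1/\nu)^{\nu-1}\ge p .
\end{equation}
The number $X$ of packets that remain is a function of $m$ independent pairs, each consisting of a slot and a gain. Changing one pair affects at most two slots, so by (C3) it changes $X$ by at most $2/s$. Since $\EE X\le(1-p)\nu$, for every $\zeta>0$ we have
\begin{equation}\label{eq:conc}
\PP\big(X>(1-p+\zeta)\nu\big)\le\exp(-\zeta^2s^2\nu/2).
\end{equation}

Choose $\zeta\in(0,p)$ with $p/(p-\zeta)<1+\varepsilon$, and put $\rho=1-p+\zeta<1$. The rule first runs stages of sizes $n,n\rho,n\rho^2,\dots$, as long as the size exceeds $n^{1/3}$. There are $O(\log n)$ such stages. By \eqref{eq:conc}, at most $n^{1/3}$ packets remain after them, except with probability $O(\log n)\exp(-\zeta^2s^2n^{1/3}/2)$.

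The rule then runs $\lceil n^{1/3}\rceil$ stages of size $n^{1/3}$. If at most $n^{1/3}$ packets enter the first of these, then by \eqref{eq:stage} some packet survives all of them with probability at most $n^{1/3}(1-p)^{n^{1/3}}$. The total failure probability is therefore at most $\exp(-cn^{1/3})$ for some $c>0$ and all large $n$.

The number of slots used is at most
\[
\frac{sn}{1-\rho}+O(n^{2/3})=\frac{p}{p-\zeta}\cdot\frac nC+O(n^{2/3}),
\]
which is at most $(1+\varepsilon)n/C$ for all large $n$. \qed

\begin{thebibliography}{99}

\bibitem{Abramson}
N.~Abramson. The ALOHA system: another alternative for computer communications. In \emph{Proc. AFIPS Fall Joint Computer Conference}, 281--285, 1970.

\bibitem{AH}
R.~Aharoni and R.~Holzman. Two and a half remarks on the Marica--Sch\"onheim inequality. \emph{J. London Math. Soc.} 48, 385--395, 1993.

\bibitem{Aldous}
D.~J. Aldous. Ultimate instability of exponential back-off protocol for acknowledgment-based transmission control of random access communication channels. \emph{IEEE Trans. Inform. Theory} 33, 219--223, 1987.

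\bibitem{AKS}
A.~Ambainis, J.~Kempe and O.~Sattath. A quantum Lov\'asz local lemma. \emph{J. ACM} 59(5), Article 24, 2012.

\bibitem{AvB}
J.~C. Arnbak and W.~van Blitterswijk. Capacity of slotted ALOHA in Rayleigh-fading channels. \emph{IEEE J. Sel. Areas Commun.} 5, 261--269, 1987.

\bibitem{BKMW}
N.~Behague, A.~Kuperus, N.~Morrison and A.~Wright. Improved bounds for cross-Sperner systems. arXiv:2302.02516, 2023.

\bibitem{BFHKL}
M.~A. Bender, M.~Farach-Colton, S.~He, B.~C. Kuszmaul and C.~E. Leiserson. Adversarial contention resolution for simple channels. In \emph{Proc. 17th ACM SPAA}, 325--332, 2005.

\bibitem{CCDKPP}
Z.~Cai, K.~Chen, S.~Du, T.~Kopelowitz, S.~Pettie and B.~Plosk. Contention resolution, with and without a global clock. arXiv:2602.12070, 2026.

\bibitem{Chlebus}
B.~S. Chlebus. Randomized communication in radio networks. In \emph{Handbook of Randomized Computing}, Kluwer, 2001. Also arXiv:1801.00074.

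\bibitem{Gladkov}
N.~Gladkov. A strong FKG inequality for multiple events. arXiv:2305.02653, 2023.

\bibitem{GJKP}
L.~A. Goldberg, M.~Jerrum, S.~Kannan and M.~Paterson. A bound on the capacity of backoff and acknowledgment-based protocols. \emph{SIAM J. Comput.} 33, 313--331, 2004.

\bibitem{GL}
L.~A. Goldberg and J.~Lapinskas. The instability of all backoff protocols. arXiv:2602.21315, 2026.

\bibitem{GMPS}
L.~A. Goldberg, P.~D. MacKenzie, M.~Paterson and A.~Srinivasan. Contention resolution with constant expected delay. \emph{J. ACM} 47, 1048--1096, 2000.

\bibitem{Harris}
T.~E. Harris. A lower bound for the critical probability in a certain percolation process. \emph{Proc. Cambridge Philos. Soc.} 56, 13--20, 1960.

\bibitem{Kelly}
F.~P. Kelly. Stochastic models of computer communication systems. \emph{J. Roy. Statist. Soc. Ser. B} 47, 379--395, 1985.

\bibitem{Kleitman}
D.~J. Kleitman. Families of non-disjoint subsets. \emph{J. Combin. Theory} 1, 153--155, 1966.

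\bibitem{MM}
J.~L. Massey and P.~Mathys. The collision channel without feedback. \emph{IEEE Trans. Inform. Theory} 31, 192--204, 1985.

\bibitem{McDiarmid}
C.~McDiarmid. On the method of bounded differences. In \emph{Surveys in Combinatorics}, 148--188, Cambridge Univ. Press, 1989.

\bibitem{MH}
J.~Mosely and P.~A. Humblet. A class of efficient contention resolution algorithms for multiple access channels. \emph{IEEE Trans. Commun.} 33, 145--151, 1985.

\bibitem{Roberts}
L.~G. Roberts. ALOHA packet system with and without slots and capture. \emph{ACM SIGCOMM Comput. Commun. Rev.} 5(2), 28--42, 1975.

\bibitem{Seymour}
P.~D. Seymour. On incomparable collections of sets. \emph{Mathematika} 20, 208--209, 1973.

\bibitem{Shearer}
J.~B. Shearer. On a problem of Spencer. \emph{Combinatorica} 5, 241--245, 1985.

\bibitem{TL}
B.~S. Tsybakov and N.~B. Likhanov. Upper bound on the capacity of a random multiple-access system. \emph{Problems Inform. Transmission} 23, 224--236, 1987.

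\end{thebibliography}

\end{document}
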